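\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}_d}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}[section]
\newtheorem{alemma}[atheorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{On sharp concentration inequalities for matrix martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

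\begin{abstract}
The matrix Freedman inequality carries a factor $\sqrt{\log d}$ in its leading term. We extend to martingales the sharp inequalities which remove this factor for independent sums. If the conditional covariance is dominated by that of a Gaussian matrix, then the largest eigenvalue is at most the Gaussian one, up to a small error. If the two covariances nearly agree, so do the whole spectra. If the entries of each increment are conditionally uncorrelated, no Gaussian model is needed: the leading term is $2\sigma$, however the variance profile is adapted to the past. An example shows that for general martingales the logarithm cannot be removed.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the spectrum of a matrix-valued martingale. Let $\HH$ be the real vector space of Hermitian $d\times d$ matrices, with operator norm $\norm{\cdot}$, semidefinite order $\preceq$, and eigenvalues $\lambda_1\ge\dots\ge\lambda_d$. Fix a filtration $\{\ff_k\}_{k=0}^n$ and martingale differences $Y_1,\dots,Y_n\in\HH$ with finite second moments. Write $\E_k=\E[\,\cdot\,|\ff_{k-1}]$ and
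\begin{equation}\label{eq:notation}
X_k=\sum_{l=1}^kY_l,\quad W_k=\E_kY_k^2,\quad V_k=\sum_{l=1}^kW_l,\quad
\Sigma_k(M)=\sum_{l=1}^k\E_l(\tr MY_l)^2 .
\end{equation}
We call the quadratic form $\Sigma_k$ on $\HH$ the {\it bracket}. Both $V_k$ and $\Sigma_k$ are $\ff_{k-1}$-measurable.

The standard bound for $X_k$ is the matrix Freedman inequality of Oliveira \cite{Oli} and Tropp \cite{Tro11}. If $\lambda_1(Y_k)\le R$ for all $k$, then for $\sigma,t>0$,
\begin{equation}\label{eq:freedman}
\PP\Big(\exists k:\ \norm{V_k}\le\sigma^2,\ \lambda_1(X_k)\ge\sigma\sqrt{2t}+\tfrac23Rt\Big)\le de^{-t}.
\end{equation}
This gives $\norm{X_n}$ of order $\sigma\sqrt{\log d}$. The order is right for diagonal matrices, but a Wigner matrix has norm about $2\sigma$. Also, \eqref{eq:freedman} says nothing about the interior of the spectrum.

All constants $c,C$ below are absolute, and $a\lesssim b$ stands for $a\le Cb$. A scalar added to a matrix means that multiple of the identity.

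\subsection{Known results}

For {\it independent} summands there is now a sharp theory. If $X$ is symmetric with independent centered entries bounded by $R$, and $\sigma^2=\max_i\sum_j\E X(i,j)^2$, then Bandeira and van Handel \cite{BaH} and Lata\l a, van Handel and Youssef \cite{LHY} showed that
\begin{equation}\label{eq:bah}
\E\norm{X}\le(2+\eps)\sigma+C(\eps)R\sqrt{\log 2d}.
\end{equation}
For any centered Gaussian matrix $G$, with the parameters $\sigma,v,\sigma_*$ of Definition~\ref{def:gauss} below, Bandeira, Boedihardjo and van Handel \cite{BBH} proved
\begin{equation}\label{eq:bbh}
\E\norm{G}\le2\sigma+C\sqrt{v\sigma}\,(\log 2d)^{3/4}.
\end{equation}
They also located the spectrum of $G$ near that of a model from free probability. So the logarithm disappears when $v$ is much smaller than $\sigma$, a phenomenon called {\it intrinsic freeness}.

Brailovskaya and van Handel \cite{BrH} transferred this to independent sums with $\norm{Y_k}\le R$. If $G$ has the covariance of $X_n$ and $A\in\HH$ is fixed, then with probability at least $1-de^{-t}$ the Hausdorff distance between the spectra of $A+X_n$ and $A+G$ is at most
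\begin{equation}\label{eq:brh}
C\big(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt\big).
\end{equation}
Tropp found another approach to such universality laws \cite{Tro26b}, and used Stahl's theorem to obtain a better one-sided comparison for the largest eigenvalue \cite{Tro26a}. See \cite{WLZ} for algorithmic versions.

Less is known under dependence. Van Werde and Sanders \cite{WS} extended the method of \cite{BrH} to summands driven by a $\psi$-mixing Markov chain, and to matrix series whose coefficients have small joint cumulants. For matrices with martingale difference entries, the limit of the empirical spectral distribution is known to be universal \cite{MPP}, but this does not control the norm. The noncommutative Burkholder--Gundy inequalities \cite{PX} apply to all martingales, and lose a power of $\log d$ in the operator norm. We know of no version of \eqref{eq:bah}, \eqref{eq:bbh} or \eqref{eq:brh} for martingales.

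\subsection{Motivation and contributions}

Freedman's inequality is used when each summand is chosen after looking at the previous ones, as in adaptive sampling or a random graph process. No mixing condition is available there.

Does the sharp theory extend to matrix martingales? If so, is it enough that the parameters $v$ and $R$ be small along each path, in the way that \eqref{eq:freedman} only asks for a pathwise bound on $\norm{V_k}$?

We show that the answer to the first question is yes and that the answer to the second is no.

\begin{enumerate}[(1)]
\item If the bracket is dominated by the covariance of a Gaussian matrix $G$, then Freedman's inequality holds with $\E\lambda_1(G)$ as its leading term (Theorem~\ref{thm:freedman}). If in addition $V_n$ is close to $\E G^2$, then the universality bound \eqref{eq:brh} holds, with the same exponents (Theorem~\ref{thm:univ}).
\item If the entries of each $Y_k$ are conditionally uncorrelated, then \eqref{eq:bah} holds, with a larger power of the logarithm in the second term (Theorem~\ref{thm:profile}). The variance profile is random and need not be close to any deterministic one. This applies, for instance, to every process which builds a simple graph one edge at a time (Corollary~\ref{cor:cases}).
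\item For general martingales intrinsic freeness is false. Even if $v$ and $R$ are polynomially small in $d$ on every path, the leading term $\sigma\sqrt{2\log d}$ of \eqref{eq:freedman} cannot be improved (Proposition~\ref{prop:optimal}).
\end{enumerate}

Our starting point is the argument used by Guo \cite{Guo} for Wasserstein rates in the scalar martingale central limit theorem, which builds on Dvoretzky \cite{Dvo} and Bolthausen \cite{Bol}. The martingale is stopped and completed by a Gaussian so that its total variance is deterministic. Lindeberg's replacement is then carried out under Gaussian smoothing by the variance {\it not yet spent}, which is predictable. Finally, the error of each step is charged to the conditional variance of that step.

For matrices the last part is the obstacle. Adding up the norms of the errors gives $\sum_k\norm{W_k}$, which can be $d$ times larger than $\norm{V_n}$. We therefore use test functions whose Taylor remainder is dominated by their own derivative in the direction $W_k$. A shift by a multiple of $W_k$ then cancels the error, and the shifts add up as matrices.

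\subsection{Plan of the paper}

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:dominated} treats dominated brackets and proves Theorems~\ref{thm:freedman} and~\ref{thm:univ}. Section~\ref{sec:profile} proves Theorem~\ref{thm:profile}. There the unspent covariance is unknown, and we smooth with the unspent variance of each row instead. The counterexample is in Section~\ref{sec:optimal}, and Section~\ref{sec:open} lists some questions. The Appendix collects the auxiliary inequalities.

\subsection{Preliminaries: Gaussian matrices and Gaussian smoothing}

\begin{definition}\label{def:gauss}
For a nonnegative quadratic form $\Gamma$ on $\HH$, let $G_\Gamma$ be a centered Gaussian element of $\HH$ with $\E(\tr MG_\Gamma)^2=\Gamma(M)$. Set
\[
\sigma(\Gamma)^2=\norm{\E G_\Gamma^2},\qquad
v(\Gamma)^2=\sup_{\tr M^2\le1}\Gamma(M),\qquad
\sigma_*(\Gamma)^2=\sup_{|u|=1}\Gamma(uu^*).
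\]
For $F:\HH\to[0,\infty)$, let $F_\Gamma(H)=\E F(H+G_\Gamma)$. We write $\Gamma\le\Gamma'$ if $\Gamma'-\Gamma$ is nonnegative.
\end{definition}

We have $\sigma_*\le\min(v,\sigma)$ and $(F_\Gamma)_{\Gamma'}=F_{\Gamma+\Gamma'}$. Write $G_\Gamma=\sum_ig_iA_i$ with independent standard normals $g_i$. Since $\norm{\sum_ix_iA_i}\le\sigma_*|x|$, each eigenvalue of $A+G_\Gamma$ is a $\sigma_*$-Lipschitz function of $(g_i)$. By Gaussian concentration,
\begin{equation}\label{eq:gausscon}
\E e^{\theta\lambda_j(A+G_\Gamma)}\le\exp\big(\theta\,\E\lambda_j(A+G_\Gamma)+\theta^2\sigma_*(\Gamma)^2/2\big).
\end{equation}
We also use the tail bound \cite[Theorem 4.1]{Tro12}
\begin{equation}\label{eq:gausstail}
\PP\big(\norm{G_\Gamma}>\sigma(\Gamma)\sqrt{2t}\big)\le2de^{-t}.
\end{equation}

\section{Main results}\label{sec:main}

In the first two theorems, $A\in\HH$ and the nonnegative form $\Sigma\ne0$ are deterministic. We put $G=G_\Sigma$, and $\sigma,v,\sigma_*$ are the parameters of $\Sigma$.

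\begin{theorem}[Sharp Freedman inequality]\label{thm:freedman}
Assume $\lambda_1(Y_k)\le R$ for all $k$, and let $\nu=\sigma_*^2+\frac13R\,\E\lambda_1(G)$. For every $t>0$,
\[
\PP\Big(\exists k:\ \Sigma_k\le\Sigma,\ \ \lambda_1(A+X_k)\ge\E\lambda_1(A+G)+\sqrt{2\nu t}+\tfrac13Rt\Big)\le de^{-t}.
\]
\end{theorem}

Suppose $\norm{Y_k}\le R$ and $t\ge\log2d$. Apply the theorem to $\pm X_k$ with $2t$ in place of $t$, and use \eqref{eq:bbh}. With probability at least $1-e^{-t}$, every $k$ with $\Sigma_k\le\Sigma$ then satisfies
\begin{equation}\label{eq:free}
\norm{X_k}\le2\sigma+C\big(\sqrt{v\sigma}\,t^{3/4}+\sqrt{R\sigma t}+Rt\big).
\end{equation}

\begin{theorem}[Universality of the spectrum]\label{thm:univ}
Assume $\norm{Y_k}\le R$ for all $k$. For $\Delta\ge0$ and $t\ge\log2d$, let
\[
\Omega_\Delta=\big\{\Sigma_n\le\Sigma,\ \norm{V_n-\E G^2}\le\Delta\big\},\qquad
\eps(t)=(\sigma_*+\Delta^{1/2})t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt .
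\]
Then
\[
\PP\Big(\Omega_\Delta\cap\Big\{\max_{1\le j\le d}\big|\lambda_j(A+X_n)-\E\lambda_j(A+G)\big|>C\eps(t)\Big\}\Big)\le e^{-t}.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item For independent summands one can take $\Sigma=\Sigma_n$ and $\Delta=0$. Theorem~\ref{thm:univ} then gives back the bound \eqref{eq:brh}, and Theorem~\ref{thm:freedman} gives a comparison of the form found in \cite{Tro26a}. The one-step estimate in the proof of Theorem~\ref{thm:freedman} follows Tropp's use of Stahl's theorem. What is new in that theorem is the passage to martingales.
\item Suppose that $Y_k=\xi_kA_{i_k}$, where the matrices $A_i$ are fixed and the index $i_k$ and the law of the scalar $\xi_k$ depend on the past in any way. If the conditional variance spent on $A_i$ is at most $b_i^2$, then $\Sigma_n\le\Sigma$ for $G=\sum_ib_ig_iA_i$.
\item The term $(\Delta t)^{1/2}$ plays the role of the fluctuation of the total conditional variance in \cite{Guo}. It cannot be reduced, as one sees by taking $X_n=0$ and $G$ diagonal with i.i.d.\ entries.
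\end{enumerate}
\end{remark}

Like \eqref{eq:freedman}, the next result involves no deterministic model.

\begin{theorem}[Adaptive variance profiles]\label{thm:profile}
Assume that each $Y_k$ is real symmetric, that $\norm{Y_k}\le R$, and that the entries $\{Y_k(i,j)\}_{i\le j}$ are uncorrelated given $\ff_{k-1}$. Let $s_k(i,j)=\sum_{l\le k}\E_lY_l(i,j)^2$, and for $\sigma>0$ let
\[
\mathcal A_k=\Big\{\max_i\sum_js_k(i,j)\le\sigma^2,\ \ \max_{i,j}s_k(i,j)\le R^2\Big\}.
\]
Then for all $\eps\in(0,1]$ and $t\ge\log2d$,
\[
\PP\Big(\exists k:\ \mathcal A_k\text{ holds and }\norm{X_k}>(2+\eps)\sigma+C(t/\eps)^{14}R\Big)\le e^{-t}.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item As an example, let an adversary repeatedly pick an empty position of a symmetric matrix, knowing all entries so far, and let that position receive a random sign. If no row receives more than $D\ge(\log d)^{29}$ entries, then the norm is at most $(2+o(1))\sqrt D$ with high probability. Theorem~\ref{thm:freedman} does not give this, because the positions are not known in advance.
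\item Wigner matrices show that the constant $2$ is optimal. We have not optimized the exponent $14$, and for independent entries the second term of \eqref{eq:bah} is much better.
\end{enumerate}
\end{remark}

One might hope that \eqref{eq:free} holds whenever $\sigma(\Sigma_n)\le\sigma$ and $v(\Sigma_n)\le v$ almost surely, or that Theorem~\ref{thm:profile} holds without the condition on correlations. The following proposition rules out both.

\begin{proposition}[The logarithm is needed in general]\label{prop:optimal}
Let $\delta\in(0,1/7]$. For all large $d$ there is a real symmetric $d\times d$ martingale such that, almost surely,
\begin{itemize}
\item $\norm{V_n}\le1$;
\item $\max_k\norm{Y_k}\le d^{-\delta/2}$ and $v(\Sigma_n)\le2d^{-\delta/2}$;
\item $\lambda_1(X_n)\ge\sqrt{(2-7\delta)\log d}$.
\end{itemize}
\end{proposition}

\section{Martingales with $\Sigma_n\le\Sigma$}\label{sec:dominated}

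Throughout this section, let
\[
T=\max\{0\le k\le n:\Sigma_k\le\Sigma\}.
\]
The bracket is nondecreasing and predictable, so $\{k\le T\}=\{\Sigma_k\le\Sigma\}\in\ff_{k-1}$ and $T$ is a stopping time.

\subsection{Lindeberg's argument, and proof of Theorem~\ref{thm:freedman}}

\begin{lemma}\label{lem:lindeberg}
Let $F:\HH\to[0,\infty)$ be continuous with at most exponential growth, and let $\kappa,a\ge0$. Assume that for each $k$, almost surely, the conditional law of $Y_k$ satisfies
\begin{equation}\label{eq:onestep}
\E_kF(H+Y_k-aW_k)\le F_{\kappa(\Sigma_k-\Sigma_{k-1})}(H)\qquad\text{for all }H\in\HH .
\end{equation}
For $k\le T$ set $U_k=F_{\kappa(\Sigma-\Sigma_k)}(A+X_k-aV_k)$. Then $U_{k\wedge T}$ is a supermartingale.
\end{lemma}

\begin{proof}
On $\{k\le T\}$ the form $\Gamma=\kappa(\Sigma-\Sigma_k)$ is nonnegative and $\ff_{k-1}$-measurable. We may therefore put $H=A+X_{k-1}-aV_{k-1}+Z$ in \eqref{eq:onestep} and integrate $Z$ against the law of $G_\Gamma$. By Fubini's theorem the left side becomes $\E_kU_k$. The right side becomes $U_{k-1}$, because $\Gamma+\kappa(\Sigma_k-\Sigma_{k-1})=\kappa(\Sigma-\Sigma_{k-1})$.
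\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:freedman}]
Let $0<\theta<3/R$, $\kappa=(1-\theta R/3)^{-1}$ and $F(H)=\tr e^{\theta H}$. By Stahl's Theorem~\ref{athm:stahl}, $F(H+xZ)=\int e^{\theta xs}\,\omega(ds)$ for a positive measure $\omega$ on $[\lambda_d(Z),\lambda_1(Z)]$. We have $e^{\theta s}\le1+\theta s+\frac\kappa2\theta^2s^2$ for $s\le R$, and $\cosh\theta s\ge1+\frac12\theta^2s^2$ for all $s$. Hence
\begin{align*}
F(H+Z)&\le F(H)+DF(H)[Z]+\tfrac\kappa2D^2F(H)[Z,Z]&&\text{if }\lambda_1(Z)\le R,\\
\tfrac12\big(F(H+Z)+F(H-Z)\big)&\ge F(H)+\tfrac12D^2F(H)[Z,Z]&&\text{for all }Z.
\end{align*}
Take $Z=Y_k$ in the first line and $Z=G_{\kappa(\Sigma_k-\Sigma_{k-1})}$ in the second. The right sides have the same conditional expectation, so \eqref{eq:onestep} holds with $a=0$.

Since $F$ is convex, $U_k\ge e^{\theta\lambda_1(A+X_k)}$. Next,
\[
\lambda_1(A+\sqrt\kappa G)\le\lambda_1(A+G)+(\sqrt\kappa-1)\lambda_1(G),
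\]
where $\sqrt\kappa-1\le(\kappa-1)/2=\kappa\theta R/6$ and $\E\lambda_1(G)\ge0$. So \eqref{eq:gausscon} gives
\[
U_0\le d\exp\big(\theta\,\E\lambda_1(A+G)+\kappa\theta^2\nu/2\big).
\]
By the maximal inequality for nonnegative supermartingales,
\[
\PP\big(\exists k\le T:\lambda_1(A+X_k)\ge\E\lambda_1(A+G)+x\big)\le d\exp\big(-\theta x+\kappa\theta^2\nu/2\big).
\]
For $x=\sqrt{2\nu t}+Rt/3$ and $1/\theta=\sqrt{\nu/(2t)}+R/3$, the exponent equals $-t$.
\end{proof}

\subsection{A smoothed eigenvalue}

Stahl's theorem only reaches the edge of the spectrum. For the $j$-th eigenvalue we use the level at which a smoothed counting function crosses $j-\frac12$, as in the definition of the Fermi level in statistical physics.

\begin{definition}
Fix $1\le j\le d$ and an integer $p\ge2\log2d$. Let $f$ be the distribution function with density $f'(x)=z_p(1+x^2)^{-p}$, where $z_p$ normalizes. For $H\in\HH$, let $\mu(H)$ be the unique real solution of
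\[
\tr f(H-\mu)=j-\tfrac12,
\]
and set $F(H)=e^{p\mu(H)}$.
\end{definition}

By the implicit function theorem $\mu$ is smooth, and
\[
DF(H)[Z]=pF(H)\tr(\rho Z),\qquad \rho=\frac{f'(H-\mu(H))}{\tr f'(H-\mu(H))}\succ0 .
\]
In particular $F$ is increasing for the order $\preceq$.

We have $\int_2^\infty(1+x^2)^{-p}dx\le5^{1-p}/2$ and $\int_{-1}^1(1+x^2)^{-p}dx\ge2^{1-p}$. Hence $1-f(2)=f(-2)\le\frac54(\frac25)^p<\frac1{2d}$. So $\tr f(H-x)$ is smaller than $j-\frac12$ at $x=\lambda_j(H)+2$, and larger at $x=\lambda_j(H)-2$. Thus
\begin{equation}\label{eq:close}
|\mu(H)-\lambda_j(H)|\le2 .
\end{equation}

\begin{lemma}\label{lem:taylor}
For all $H,Z\in\HH$ we have $|D^2F(H)[Z,Z]|\lesssim p\,DF(H)[Z^2]$. If $p\norm Z\le1$, then
\[
\big|F(H+Z)-F(H)-DF(H)[Z]-\tfrac12D^2F(H)[Z,Z]\big|\lesssim p^2\norm Z\,DF(H)[Z^2].
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $\Psi(M)=\tr f(M)$. We claim that for $M,Z\in\HH$ and $l\in\{2,3\}$,
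\begin{align}
|D^l\Psi(M)[Z,\dots,Z]|&\lesssim p^{l-1}\norm Z^{l-2}\tr(Z^2f'(M)),\label{eq:psi}\\
\big|\partial_x\tr(Z^2f'(M+xZ))|_{x=0}\big|&\lesssim p\norm Z\tr(Z^2f'(M)).\label{eq:psi2}
\end{align}
The derivative in \eqref{eq:psi} equals $\partial_x^{l-1}\tr(Zf'(M+xZ))$ at $x=0$. The matrix $f'(M)/z_p$ is a product of $2p$ factors $(1\pm iM)^{-1}$. Each differentiation replaces one factor by $\mp i(1\pm iM)^{-1}Z(1\pm iM)^{-1}$. We get at most $(3p)^{l-1}$ terms of the form
\[
z_p\tr(ZO_1S^{q_1}\cdots ZO_lS^{q_l}),\qquad S=(1+M^2)^{-1/2}\preceq1,
\]
where the $O_i$ are unitaries commuting with $S$, and $\sum q_i\ge2p$. By Lemma~\ref{alem:trace}, each term is at most $\norm Z^{l-2}\tr(Z^2f'(M))$ in modulus. The derivative in \eqref{eq:psi2} is a sum of $2p$ such terms with $l=3$ and $q_1=0$. This proves the claim.

{\bf Step 2.} Let $\varphi(x)=\mu(H+xZ)$ and $M=H+xZ-\varphi(x)$. Put $N=\tr f'(M)$, $\rho=f'(M)/N$ and $q(x)=\tr(\rho Z^2)$. Then $\varphi'=\tr(\rho Z)$, so $|\varphi'|\le\norm Z$ and $\varphi'^2\le q$. The matrix $\bar Z=Z-\varphi'$ satisfies $\norm{\bar Z}\le2\norm Z$ and $\tr(\rho\bar Z^2)\le q$. Differentiating $\Psi(M)=j-\frac12$ two and three times gives
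\[
N\varphi''=D^2\Psi(M)[\bar Z,\bar Z],\qquad
N\varphi'''=D^3\Psi(M)[\bar Z,\bar Z,\bar Z]-3\varphi''\tr(f''(M)\bar Z).
\]
Also
\[
Nq'=\partial_y\tr(Z^2f'(M+yZ))|_{y=0}-\varphi'\tr(Z^2f''(M))-q\tr(f''(M)\bar Z).
\]
Since $|f''|\le pf'$, Step 1 yields
\[
|\varphi''|\lesssim pq,\qquad|\varphi'''|\lesssim p^2\norm Zq,\qquad|q'|\lesssim p\norm Zq .
\]
Let $h=pe^{p\varphi}q=DF(H+xZ)[Z^2]$. These bounds give
\[
|(e^{p\varphi})''|\lesssim ph,\qquad|(e^{p\varphi})'''|\lesssim p^2\norm Zh,\qquad|h'|\lesssim p\norm Zh .
\]
The first of them, at $x=0$, is the first assertion. If $p\norm Z\le1$, the last gives $h(x)\lesssim h(0)$ on $[0,1]$, and Taylor's formula gives the second assertion.
\end{proof}

A Gaussian matrix is unbounded, so Lemma~\ref{lem:taylor} does not apply to it. We reach it by repeated doubling.

\begin{proposition}\label{prop:onestep}
There are $c_0,C_0>0$ with the following property. If $Y\in\HH$ is centered with covariance form $\Gamma$, and $\norm Y\le R\le c_0/p$, then
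\[
\E F\big(H+Y-C_0p^2R\,\E Y^2\big)\le F_\Gamma(H)\qquad\text{for all }H\in\HH.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $Z,Z'$ be centered, with the same covariance and with norms at most $r\le2c_0/p$. Let $W=\E Z^2$ and $a=C_1p^2r$. We show that, for $C_1$ large and then $c_0$ small,
\begin{equation}\label{eq:swap}
\E F(H+Z-aW)\le\E F(H+Z').
\end{equation}
For small $c_0$ we have $ar\le1$ and $2pr\le1$. Then $\norm{Z-aW}\le2r$ and $\E(Z-aW)^2=W+a^2W^2\preceq2W$. Expand both sides of \eqref{eq:swap} by Lemma~\ref{lem:taylor}. The terms $\E D^2F(H)[Z,Z]$ and $\E D^2F(H)[Z',Z']$ cancel. So the left side minus the right side is at most
\[
-aDF(H)[W]+\tfrac{a^2}2D^2F(H)[W,W]+Cp^2rDF(H)[W]
\le\big(-a+Cpr\,a+Cp^2r\big)DF(H)[W].
\]
Here we used $a^2W^2\preceq arW$. The right side is nonpositive if $C_1\ge2C$ and $4Cc_0\le1$.

{\bf Step 2.} Let $S_l$ be $2^{-l/2}$ times the sum of $2^l$ independent copies of $Y$. To pass from $S_l$ to $S_{l+1}$, replace the summands one at a time by independent copies of $2^{-(l+1)/2}(Y'+Y'')$, where $Y',Y''$ are independent copies of $Y$. Each replacement is covered by \eqref{eq:swap} with $r=2^{(1-l)/2}R$ and $W=2^{-l}\E Y^2$. Hence, for all $H$,
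\[
\E F\big(H+S_l-2^{(1-l)/2}C_1p^2R\,\E Y^2\big)\le\E F(H+S_{l+1}).
\]
We chain these inequalities. Since $\sum_{l\ge0}2^{(1-l)/2}<5$ and $F$ is increasing,
\[
\E F(H+Y-5C_1p^2R\,\E Y^2)\le\E F(H+S_l)\qquad\text{for every }l.
\]
By the central limit theorem, $S_l$ converges in law to $G_\Gamma$. The variables $F(H+S_l)$ are uniformly integrable, by \eqref{eq:close} and Hoeffding's inequality for the entries of $S_l$. Let $l\to\infty$.
\end{proof}

\subsection{The completed martingale, and proof of Theorem~\ref{thm:univ}}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $p=\lceil2t\rceil$. After multiplying all matrices by a constant, we may assume
\[
pR/c_0+(p^2R\sigma^2)^{1/3}+\sigma_*\sqrt p=1 .
\]
Then $1+\sqrt{\Delta t}\lesssim\eps(t)$. On an enlarged probability space, let $G'$ be centered Gaussian with covariance $\Sigma-\Sigma_T$ given $\ff_n$, and set
\[
\hat X=X_T+G'.
\]
Note that $\E[G'^2|\ff_n]=\E G^2-V_T$. In particular $0\preceq V_T\preceq\sigma^2$.

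Fix $j$. By Proposition~\ref{prop:onestep}, Lemma~\ref{lem:lindeberg} applies with $\kappa=1$ and $a=C_0p^2R$. It gives
\[
\E F(A+\hat X-aV_T)=\E U_T\le U_0=\E F(A+G).
\]
We have $\norm{aV_T}\le C_0$ and $p\sigma_*^2\le1$. So \eqref{eq:close} and \eqref{eq:gausscon} imply
\[
\E e^{p\lambda_j(A+\hat X)}\le e^{(C_0+4)p}\,\E e^{p\lambda_j(A+G)}\le\exp\big(p\,\E\lambda_j(A+G)+(C_0+5)p\big).
\]
Hence $\lambda_j(A+\hat X)>\E\lambda_j(A+G)+C_0+7$ with probability at most $e^{-2p}\le e^{-4t}$. The same argument for $-A$ and $-Y_k$ bounds the lower tails. Therefore
\[
\max_j|\lambda_j(A+\hat X)-\E\lambda_j(A+G)|\le C_0+7
\]
outside an event of probability $2de^{-4t}\le e^{-3t}$.

On $\Omega_\Delta$ we have $T=n$ and $\sigma(\Sigma-\Sigma_n)^2\le\Delta$. By \eqref{eq:gausstail}, on this event $\norm{\hat X-X_n}>\sqrt{6\Delta t}$ has conditional probability at most $2de^{-3t}\le e^{-2t}$. Weyl's inequality and $e^{-3t}+e^{-2t}\le e^{-t}$ finish the proof.
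\end{proof}

\section{Adaptive variance profiles}\label{sec:profile}

This section proves Theorem~\ref{thm:profile}. Let $c_1>0$ be a small absolute constant. No implied constant below depends on it. Set
\[
\beta=\frac{\sqrt\eps}2,\qquad m=\frac1{\sqrt{1+2\beta}},\qquad p=\lceil6t\rceil,\qquad\gamma=\frac{c_1\beta^2}p,\qquad K=\gamma^{-2}.
\]
Then $2^{-1/2}\le m<1$, $m+1/m\le2+\eps$, $p\ge5$, and $1/\gamma\lesssim t/(c_1\eps)$.

Write $|M|_\infty=\max_{i,j}|M(i,j)|$ and $\tau_k(i,j)=\E_kY_k(i,j)^2$. Let $M$ be real symmetric. Because the entries of $Y_k$ are uncorrelated, $\E_k[Y_kMY_k]$ has diagonal entries $\sum_j\tau_k(i,j)M(j,j)$ and off-diagonal entries $\tau_k(i,j)M(i,j)$. In particular $W_k$ is diagonal, with $W_k(i,i)=\sum_j\tau_k(i,j)$. By diagonal dominance,
\begin{equation}\label{eq:entry}
\pm\,\E_k[Y_kMY_k]\preceq2|M|_\infty W_k .
\end{equation}

The events $\mathcal A_k$ are decreasing and predictable, so we may replace $Y_k$ by $Y_k\mathbf 1_{\mathcal A_k}$. We may also replace $\sigma$ by $\max(\sigma,\gamma^{-14}R)$ and rescale. It is thus enough to assume that, almost surely,
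\begin{equation}\label{eq:reduce}
V_n\preceq1,\qquad\max_{i,j}s_n(i,j)\le R^2,\qquad R\le\gamma^{14},
\end{equation}
and to show that $\max_k\lambda_1(X_k)\le2+\eps$ with probability at least $1-e^{-t}/2$. The same bound then applies to $-X_k$.

For complex $w\ne0$, define
\[
Q_k(w)=\frac1w+wV_k-X_k=\Big(w+\frac1w\Big)-X_k-w(1-V_k),\qquad J_k(w)=Q_k(w)^{-1}.
\]
The second expression explains the definition. For $|w|<1$, the Stieltjes transform of the semicircle law at $w+1/w$ equals $w$. The term $w(1-V_k)$ stands in for the noise still to come, and it involves only the unspent variance of each row. The matrix $Q_k$ is also a weighted form of the matrix in the Ihara--Bass formula; see \cite{BBK} for its use with independent entries.

In this section, let
\[
T=\min\{k:\lambda_d(Q_k(m))<1/K\},\qquad\min\emptyset=\infty .
\]
If $T=\infty$, then $X_k\preceq1/m+mV_k\preceq2+\eps$ for all $k$. So our goal is
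\begin{equation}\label{eq:goal}
\PP(T\le n)\le e^{-t}/2 .
\end{equation}
To prove it we may set $Y_k=0$ for $k>T$. One step changes $Q_k(m)$ by at most $2R$ in norm, so $Q_k(m)\succeq1/(2K)$ for all $k$. On the disc $\mathbb D=\{w:|w-m|\le1/(20K)\}$ we have $\norm{Q_k(w)-Q_k(m)}\le4|w-m|$. Hence
\begin{equation}\label{eq:apriori}
\norm{J_k(w)}\le4K\qquad\text{for all }k\le n,\ w\in\mathbb D .
\end{equation}

\subsection{A modified resolvent}

We first show that the entries of $J_k$ hardly move. For this we replace $J_k$ by an exact martingale. The construction is a discrete form of the random characteristics of von Soosten and Warzel \cite{SW}.

\begin{proposition}\label{prop:entries}
With probability at least $1-e^{-t}/4$, for every $k\le n$,
\begin{equation}\label{eq:local}
\sup_{w\in\mathbb D}|J_k(w)-w|_\infty\le\gamma^4 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $w\in\mathbb D$ and put $u=1/\gamma$. Define
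\[
\hat J_0=w,\qquad\hat J_k=\hat J_{k-1}+\hat J_{k-1}Y_k\hat J_{k-1}.
\]
Stop this recursion at the first time $S$ at which $\norm{\hat J_S}>5K$, with $S=n$ if there is none, and keep $\hat J_k$ constant afterwards. Then $\hat J_k$ is a martingale of complex symmetric matrices, and $\norm{\hat J_k}\le6K$.

{\bf Step 1.} For a row $a$, let $L_k(a)=\sum_i\max_{l\le k}|\hat J_l(a,i)|^2$ and $L_{-1}(a)=0$. Doob's inequality for each entry gives
\[
\E[L_n(a)-L_{k-1}(a)\,|\ff_k]\le\sum_i\E\Big[\max_{l\ge k}|\hat J_l(a,i)|^2\Big|\ff_k\Big]\le4\sum_i\E\big[|\hat J_n(a,i)|^2\big|\ff_k\big]\le144K^2 .
\]
By Lemma~\ref{alem:garsia}, $\max_aL_n(a)\lesssim K^2u$ outside an event of probability $2de^{-u}$.

{\bf Step 2.} The scalar martingale $\hat J_k(a,b)$ has increments at most $25K^2R$. Since the entries of $Y_k$ are uncorrelated, its total conditional variance is at most
\[
2\sum_k\sum_{i,j}\tau_k(i,j)|\hat J_{k-1}(a,i)|^2|\hat J_{k-1}(b,j)|^2\le2R^2L_n(a)L_n(b),
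\]
by \eqref{eq:reduce}. Apply \eqref{eq:freedman} in dimension one to its real and imaginary parts, with both signs. Outside an event of probability $Cd^2e^{-u}$,
\begin{equation}\label{eq:hatentries}
\max_k|\hat J_k-w|_\infty\lesssim RK^2u^{3/2}.
\end{equation}

{\bf Step 3.} For $k\le S$ we have $\hat J_k=(1+\hat J_{k-1}Y_k)\hat J_{k-1}$. So $\hat J_k$ is invertible, and
\[
\hat J_k^{-1}=\hat J_{k-1}^{-1}-Y_k+Y_kN_kY_k,\qquad N_k=(1+\hat J_{k-1}Y_k)^{-1}\hat J_{k-1}.
\]
Here $\norm{N_k}\lesssim K$ and $\norm{N_k-\hat J_{k-1}}\lesssim K^2R$. Summing, for $k\le S$,
\begin{align*}
\hat J_k^{-1}-Q_k(w)={}&\sum_{l\le k}\E_l[Y_l(\hat J_{l-1}-w)Y_l]+\sum_{l\le k}\E_l[Y_l(N_l-\hat J_{l-1})Y_l]\\
&+\sum_{l\le k}\big(Y_lN_lY_l-\E_l[Y_lN_lY_l]\big).
\end{align*}
We bound the Hermitian and anti-Hermitian parts of each sum separately, using $\sum_lW_l\preceq1$.
\begin{itemize}
\item By \eqref{eq:entry} and \eqref{eq:hatentries}, the first sum has norm $\lesssim RK^2u^{3/2}$.
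\item Since $\pm YMY\preceq\norm MY^2$ for Hermitian $M$, the second has norm $\lesssim K^2R$.
\item The third is a martingale. Its increments have norm $\lesssim KR^2$ and conditional second moments $\preceq CK^2R^2W_l$. By \eqref{eq:freedman}, its norm stays $\lesssim KRu$ outside an event of probability $4de^{-u}$.
\end{itemize}
With \eqref{eq:apriori} and the resolvent identity, we get for $k\le S$
\[
\norm{\hat J_k-J_k(w)}\lesssim RK^4u^{3/2}\le\gamma^{9/2}.
\]
In particular $\norm{\hat J_S}\le5K$, so $S=n$. Together with \eqref{eq:hatentries}, this shows that $\max_k|J_k(w)-w|_\infty\lesssim\gamma^{9/2}$ outside an event of probability $Cd^2e^{-u}$.

{\bf Step 4.} By \eqref{eq:apriori}, $J_k$ is $CK^2$-Lipschitz on $\mathbb D$. Apply Step 3 on a $\gamma^9$-net of $\mathbb D$ with at most $C\gamma^{-14}$ points. For small $c_1$ this gives \eqref{eq:local}. The failure probability is at most $C\gamma^{-14}d^2e^{-1/\gamma}$, which is at most $e^{-t}/4$ because $1/\gamma\ge24t/c_1$.
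\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}

Proposition~\ref{prop:entries} does not bound $\norm{J_k}$, since a large eigenvalue with a spread-out eigenvector changes each entry very little. We exclude such an eigenvalue with a barrier potential, in the spirit of \cite{BSS,LS}. Let
\[
B_k=m^{-2}-(1+\gamma)V_k,\qquad P_k=B_k^{1/2}J_k(m)B_k^{1/2},\qquad\Phi_k=\tr P_k^p .
\]
Note that $\beta\preceq B_k\preceq2$ and $P_k\succ0$. The decrease of $B_k$ will pay for the repulsion between eigenvalues, with a margin $\gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Let $T'$ be the minimum of $n$, $T$ and the first $k$ at which \eqref{eq:local} fails. In Steps 1--3 we work on $\{k<T'\}$. We write $J,B,P,V$ for $J_k(m),B_k,P_k,V_k$, and $Y,W$ for $Y_{k+1},W_{k+1}$. Thus $0\prec J\preceq K$ and $\norm P\le2K$.

{\bf Step 1.} Let $B^\circ=m^{-2}-V\succeq2\beta$. At $w=m$,
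\[
\partial_wJ_k=JB^\circ J,\qquad\tfrac12\partial_w^2J_k=JB^\circ JB^\circ J-m^{-3}J^2 .
\]
Cauchy's estimates and \eqref{eq:local} give
\[
|JB^\circ J-1|_\infty\le20\gamma^2,\qquad|JB^\circ JB^\circ J-m^{-3}J^2|_\infty\le400 .
\]
For a positive semidefinite matrix, $|\cdot|_\infty$ is the largest diagonal entry. Since $2\beta J^2\preceq JB^\circ J$, we get $|J^2|_\infty\le1/\beta$, and then $|JB^\circ JB^\circ J|_\infty\lesssim1/\beta$. Let $e_i$ be the coordinate vectors. As $B=B^\circ-\gamma V$ and $\gamma^2K=1$,
\[
(JBJBJ)(i,i)=|J^{1/2}BJe_i|^2\le2|J^{1/2}B^\circ Je_i|^2+2\gamma^2K|Je_i|^2\le C_2/\beta
\]
for an absolute constant $C_2\ge1$.

Put $\tilde Y=B^{-1/2}YB^{-1/2}$ and $\tilde W=B^{-1/2}WB^{-1/2}$. By \eqref{eq:entry} and $JBJ\preceq JB^\circ J$, these bounds become
\begin{equation}\label{eq:moments}
\begin{aligned}
\E_{k+1}\tilde Y^2&\preceq\beta^{-1}\tilde W,&\E_{k+1}[\tilde YP\tilde Y]&\preceq(m+2\gamma^4)\tilde W,\\
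\E_{k+1}[\tilde YP^2\tilde Y]&\preceq(1+40\gamma^2)\tilde W,\qquad&\E_{k+1}[\tilde YP^3\tilde Y]&\preceq2C_2\beta^{-1}\tilde W .
\end{aligned}
\end{equation}

{\bf Step 2.} We have
\[
\Phi_{k+1}=\tr\big[(P^{-1}-\tilde Y+m\tilde W)^{-1}\big(1-(1+\gamma)\tilde W\big)\big]^p .
\]
Let $r=R/\beta$, so that $\norm{\tilde Y}\le r$, $\norm{\tilde W}\le r^2$ and $16pKr\le1$. Expand the inverse as a Neumann series. Then $\Phi_{k+1}$ is a sum of traces of words in $P$ and the two letters $\tilde Y,\tilde W$. Writing out the words with at most one letter, and those whose only letters are two $\tilde Y$'s, we get
\begin{align}
\Phi_{k+1}-\Phi_k={}&p\tr(P^{p+1}\tilde Y)-pm\tr(P^{p+1}\tilde W)-p(1+\gamma)\tr(P^p\tilde W)\notag\\
&+p\tr(P^{p+1}\tilde YP\tilde Y)+\frac p2\sum_{a=2}^p\tr(P^{p+2-a}\tilde YP^a\tilde Y)+\mathcal R .\label{eq:expand}
\end{align}

A word with $l$ letters has degree between $p$ and $p+l$ in $P$. The absolute coefficients of such words add up to at most the coefficient of $x^l$ in $\big(\frac{1+2x}{1-2x}\big)^p$. Taking $x=1/(4p)$ shows that this is at most $3(4p)^l$.

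Suppose a word has $l\ge2$ letters, of which $l'$ are $\tilde W$. Apply Lemma~\ref{alem:trace} to the letters $\tilde Y$ and $\tilde W/r$, and note that $(\tilde W/r)^2\preceq\tilde W$. The trace of the word is then at most
\[
r^{l+l'-2}(2K)^l\tr\big(P^p(\tilde Y^2+\tilde W)\big)
\]
in modulus. All words in $\mathcal R$ have $l\ge2$ and $l+l'\ge3$. Summing over them and using \eqref{eq:moments},
\begin{equation}\label{eq:rem}
\E_{k+1}|\mathcal R|\lesssim(pK)^3R\beta^{-2}\tr(P^p\tilde W)\le p\gamma^6\tr(P^p\tilde W).
\end{equation}

{\bf Step 3.} In an eigenbasis of $P$ one sees that $a\mapsto\tr(P^{p+2-a}\tilde YP^a\tilde Y)$ is nonnegative, convex, and symmetric about $(p+2)/2$. So in \eqref{eq:expand} the terms $a=2$ and $a=p$ are equal, and every other term of the sum is at most the term $a=3$. The term linear in $\tilde Y$ has conditional mean zero. By \eqref{eq:moments} and \eqref{eq:rem},
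\[
\E_{k+1}\Phi_{k+1}-\Phi_k\le p\tr\Big(\tilde W\Big[2\gamma^4P^{p+1}+(40\gamma^2+C\gamma^6-\gamma)P^p+\frac{C_2p}\beta P^{p-1}\Big]\Big).
\]
Let $K_0=2C_2p/(\beta\gamma)$. Since $2\gamma^4P\preceq4\gamma^2$, for small $c_1$ the matrix in square brackets is at most
\[
\tfrac\gamma2P^{p-1}(K_0-P)\preceq\tfrac\gamma2K_0^p .
\]
As $\tr\tilde W\le\beta^{-1}\tr W$ and $p\gamma\le\beta$, we conclude that
\[
\E_{k+1}\Phi_{k+1}-\Phi_k\le K_0^p\t r W_{k+1}\qquad\text{on }\{k<T'\}.
\]

{\bf Step 4.} We have $\Phi_0=dm^{-p}\le dK_0^p$ and $\tr V_n\le d$. Summing over $k$ gives $\E\Phi_{T'}\le2dK_0^p$.

Suppose that $T\le n$ and that \eqref{eq:local} holds for all $k$. Then $T'=T$ and $\norm{P_T}\ge\beta\norm{J_T(m)}>\beta K$. By the choice of $\gamma$,
\[
K_0=2C_2c_1\beta K\le\beta K/e
\]
for small $c_1$. Markov's inequality bounds the probability of this event by $2de^{-p}\le e^{-5t}\le e^{-t}/4$. With Proposition~\ref{prop:entries}, this proves \eqref{eq:goal}.
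\end{proof}

\subsection{Two special cases}

\begin{corollary}\label{cor:cases}
Let $\eps\in(0,1]$ and $t\ge\log2d$.
\begin{enumerate}[(i)]
\item Start from the empty graph on $d$ vertices. At each step add one new edge, whose distribution depends on the past in an arbitrary way. Let $\mathsf A_k$ be the adjacency matrix and $\Lambda_k=\sum_{l\le k}\E_l[\mathsf A_l-\mathsf A_{l-1}]$ its compensator. Fix $D>0$. With probability at least $1-3e^{-t}$,
\[
\norm{\mathsf A_k-\Lambda_k}\le(2+\eps)\sqrt D+C(t/\eps)^{15}
\]
for every $k$ at which all row sums of $\Lambda_k$ are at most $D$.
\item Let $x_1,\dots,x_n\in\R^d$ be adapted, with $|x_k|^2\le R$. Assume that $\mathrm{Var}(x_k^\top Mx_k|\ff_{k-1})\le L\tr M^2$ for all real symmetric $M$. With probability at least $1-e^{-t}$,
\[
\Big\lVert\sum_{k=1}^n\big(x_kx_k^\top-\E_kx_kx_k^\top\big)\Big\rVert\le(1+\eps)\sqrt{2Lnd}+C\big(\sqrt{Lnt}+Rt/\eps\big).
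\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $\Pi_k=\Lambda_k-\Lambda_{k-1}$, so that $\norm{\Pi_k}\le1$. Adjoin independent random signs $\xi_k$, and put
\[
Y_k^\pm=\mathsf A_k-\mathsf A_{k-1}-\Pi_k\pm\xi_k\Pi_k .
\]
For pairs of vertices $e,e'$ we have $\E_k[Y_k^\pm(e)Y_k^\pm(e')]=\Pi_k(e)\mathbf 1_{e=e'}$. So both sequences have uncorrelated entries, with $s_k=\Lambda_k$ and $\norm{Y_k^\pm}\le3$.

For a fixed pair $e$, the process $\exp(\Lambda_k(e))\mathbf 1_{\mathsf A_k(e)=0}$ is a supermartingale, because $(1-x)\exp(x)\le1$. Moreover, $\Lambda_k(e)$ grows by at most one at the step when $e$ is added, and is constant afterwards. Thus $\max_e\Lambda_n(e)\le3t+1$ outside an event of probability $d^2\exp(-3t)\le\exp(-t)$. Apply Theorem~\ref{thm:profile} to $Y^+$ and $Y^-$ with $R=3+\sqrt{3t+1}$. The average of these two martingales is $\mathsf A_k-\Lambda_k$.

(ii) The increments have norm at most $R$. Their bracket is dominated by the covariance of the GOE matrix $G$ with $\E(\tr MG)^2=Ln\tr M^2$ for real symmetric $M$. It has $\sigma_*^2=Ln$ and $\E\lambda_1(G)\le\sqrt{2Lnd}$; see \cite{DS}. Apply Theorem~\ref{thm:freedman} with both signs and with $2t$ in place of $t$.
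\end{proof}

\section{Optimality of the logarithm: Proof of Proposition~\ref{prop:optimal}}\label{sec:optimal}

A small value of $v$ keeps an increment from commuting with an independent copy of itself. It does not keep the increment from commuting with the current value of the martingale.

\begin{example}\label{ex}
Let $n=\lceil d^\delta\rceil\ge2$. Given $X_{k-1}$, define $Y_k$ separately on each eigenspace $E$ of $X_{k-1}$. Let $r=\dim E$.
\begin{itemize}
\item If $r<n$, put $Y_k=0$ on $E$.
\item If $r\ge n$, put $Y_k=n^{-1/2}OZO^\top$ on $E$. Here $O$ is a uniformly random orthogonal map of $E$. The symmetric map $Z$ has $\lfloor r/2\rfloor$ eigenvalues $1$, as many eigenvalues $-1$, and one eigenvalue $0$ if $r$ is odd.
\end{itemize}
The maps $O$ are conditionally independent given the past.
\end{example}

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
In Example~\ref{ex}, $\E_kY_k=0$ because $\tr Z=0$. Also $Y_k^2\preceq1/n$. So $\norm{V_n}\le1$ and $\norm{Y_k}\le d^{-\delta/2}$.

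The orthogonal group acts irreducibly on the traceless symmetric $r\times r$ matrices. This space has dimension $r(r+1)/2-1\ge r^2/2$. Hence, for symmetric $M$ on $E$,
\[
\E(\tr MOZO^\top)^2\le\frac{\tr Z^2\,\tr M^2}{r^2/2}\le\frac2n\tr M^2 .
\]
Adding over the eigenspaces and over $k$ gives $v(\Sigma_n)^2\le2/n$.

Since $Y_k$ commutes with $X_{k-1}$, the eigenvalues of $\sqrt nX_k$ are integers in $[-k,k]$. Let $N_k(x)$ be the multiplicity of $x$, and let $\mathsf P$ be the transition operator of simple random walk on $\Z$. At each step and each site, fewer than $n$ eigenvalues stay where they are. The others split evenly between the two neighbors. Fewer than $2n$ sites are occupied, so $\norm{N_k-\mathsf PN_{k-1}}_{\ell^1}\le4n^2$. As $\mathsf P$ is an $\ell^1$ contraction,
\[
\norm{N_n-d\,\mathsf P^n\mathbf 1_{\{0\}}}_{\ell^1}\le4n^3=d^{3\delta+o(1)} .
\]
Since $\log d=o(n)$, Stirling's formula shows that $d\,\mathsf P^n\mathbf 1_{\{0\}}$ gives mass $d^{7\delta/2+o(1)}$ to the set $\{x\ge\sqrt{(2-7\delta)n\log d}\}$. For large $d$ this exceeds $4n^3$, so $N_n$ charges that set.
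\end{proof}

\section{Some open questions}\label{sec:open}

\begin{enumerate}
\item What is the smallest power of $t$ for which Theorem~\ref{thm:profile} holds? Does adaptivity force it to exceed the power $1/2$ in \eqref{eq:bah}?
\item What is the optimal dependence on $R$ in Theorems~\ref{thm:freedman} and~\ref{thm:univ}? We do not claim that our exponents are optimal.
\item Let $Y_k=\xi_kA_{i_k}$ with fixed matrices $A_i$ that are orthogonal in the trace inner product. Is $\norm{X_n}$ at most about $2\sigma$ when $\norm{V_n}\le\sigma^2$ and $v(\Sigma_n),R$ are small? Theorem~\ref{thm:profile} treats the symmetric matrix units.
\item Is there a version of Theorem~\ref{thm:univ} under Orlicz moment conditions on $\norm{Y_k}$, like those in \cite{Guo}?
\end{enumerate}

\appendix
\section{Appendix}

\subsection{A trace inequality}

Similar inequalities, proved by the same interpolation, are used in \cite{BrH}.

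\begin{alemma}\label{alem:trace}
Let $l\ge2$, and let $Z_1,\dots,Z_l\in\HH$ have norm at most $r$. Let $S\succ0$, let $O_1,\dots,O_l$ be unitaries commuting with $S$, and let $q_1,\dots,q_l\ge0$ have sum $q$. Then
\[
|\tr(Z_1O_1S^{q_1}\cdots Z_lO_lS^{q_l})|\le r^{l-2}\max_i\tr(Z_i^2S^q).
\]
\end{alemma}

\begin{proof}
Let $h(q_1,\dots,q_l)$ be the supremum of the left side over all admissible $O_i$. Imaginary powers of $S$ can be absorbed in the $O_i$, so the three lines theorem shows that $h$ is log-convex. It therefore suffices to treat the vertices of the simplex $\{\sum q_i=q\}$. By cyclicity, suppose $q_l=q$. The trace is then $\tr(S^{q/2}Z_1O_1\cdots Z_lS^{q/2}O_l)$. By the Cauchy--Schwarz inequality, its modulus is at most $r^{l-2}(\tr Z_1^2S^q)^{1/2}(\tr Z_l^2S^q)^{1/2}$.
\end{proof}

\subsection{Garsia's inequality}

The following lemma is classical \cite{Gar}.

\begin{alemma}\label{alem:garsia}
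Let $0=L_{-1}\le L_0\le\dots\le L_n$ be adapted, with $\E[L_n-L_{k-1}|\ff_k]\le b$ for $0\le k\le n$. Then $\PP(L_n\ge2bu)\le2e^{-u}$ for $u>0$.
\end{alemma}

\begin{proof}
We have $\E L_n\le b$. For an integer $q\ge2$,
\[
L_n^q=q\int_0^{L_n}(L_n-x)\,d(x^{q-1})\le q\sum_{k=0}^n(L_n-L_{k-1})(L_k^{q-1}-L_{k-1}^{q-1}).
\]
Conditioning the $k$-th term on $\ff_k$ gives $\E L_n^q\le qb\,\E L_n^{q-1}$. So $\E L_n^q\le q!\,b^q$, and $\E e^{L_n/(2b)}\le2$.
\end{proof}

\subsection{Stahl's theorem}

\begin{atheorem}[\cite{Sta}]\label{athm:stahl}
For $H,Z\in\HH$ there is a finite positive measure $\omega$ on $[\lambda_d(Z),\lambda_1(Z)]$ such that $\tr e^{H+xZ}=\int e^{xs}\,\omega(ds)$ for all $x\in\R$.
\end{atheorem}

\end{document}
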